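\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{algo}[thm]{Algorithm}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Pol}{\mathbb{P}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\B}{\mathfrak{B}}
\newcommand{\nn}{\boldsymbol{n}}
\newcommand{\jump}[1]{[\![#1]\!]}
\newcommand{\enorm}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\scp}[2]{\langle #1,\,#2\rangle}
\newcommand{\ADGM}{\textsf{ADGM}}
\newcommand{\DGFEM}{\textsf{DGFEM}}
\DeclareMathOperator{\err}{err}
\DeclareMathOperator{\dist}{dist}

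\begin{document}

\title[Adaptive DG methods for hyperbolic problems]{Convergence and
optimal rates of adaptive discontinuous Galerkin methods for
hyperbolic problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We analyse adaptive discontinuous Galerkin methods for Friedrichs
systems, which include linear transport and symmetric hyperbolic
systems in space-time. The scheme is the standard one, with any
polynomial degree $r$ and arbitrary hanging nodes. We prove that the
customary marking strategies lead to convergence to the strong
solution, without regularity assumptions. In contrast to the elliptic
case, the maximum strategy turns out not to be rate optimal. A marking
strategy with memory, combined with averaging of the iterates, is
shown to attain every rate $s<1/2$ that the a priori error bound
admits on optimally chosen partitions. With $N$ elements in $d$
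variables, it also attains the sharp order $N^{-(r+1/2)/d}$ whenever
the solution lies in a space $W^{r+1,\tau}\subset H^1$ with
$\tau\ge1$. The analysis needs neither a reliable estimator nor error
reduction. It rests on a bound of the squared error by the scalar
product of the indicators with the local best approximation errors.
\end{abstract}

\maketitle

\section{Introduction}

Discontinuous Galerkin finite element methods (\DGFEM) were invented
for the transport equation \cite{RH73,LR74}, and hyperbolic problems
remain a principal field of application. Since the solutions have
fronts and other local features, the methods are often run
adaptively (\ADGM), that is, within the loop
\begin{equation}\label{SEMR}
 \textsf{SOLVE}\to\textsf{ESTIMATE}\to\textsf{MARK}\to\textsf{REFINE}.
\end{equation}
Error indicators for this purpose have been derived by duality
\cite{HMSW99,HS01}, under a saturation assumption \cite{Bur09}, and on
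meshes aligned with the flow \cite{GHM14}.

For elliptic problems the behaviour of \eqref{SEMR} is well
understood. Conforming methods converge for a wide class of marking
strategies \cite{MSV08,Sie11}, and they do so with optimal rates for
D\"orfler marking \cite{Doe96,Ste07,CFPP14,Fei22}. For the Poisson
problem, optimal rates were recently extended to all bulk parameters
\cite{DS26} and, with an interior node property, to the maximum
strategy \cite{Li26}. For interior penalty methods with a large
penalty, convergence and optimal rates are due to \cite{KP07} and
\cite{BN10}. Kreuzer and Georgoulis \cite{KG18} proved convergence for
all coercive penalties and general marking. An instance optimal method
with coarsening for the heat equation is given in \cite{FGN26}.

All these results use an estimator that bounds the error from above.
For hyperbolic problems the natural residual estimator does not do so;
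see Remark~\ref{rem:unreliable}. Moreover, errors are transported. An
indicator can be large on an element on which the exact solution
vanishes, and refining that element only moves the indicator
downstream.

Accordingly, the few available results concern other discretisations.
Least-squares methods converge, without a rate, under general
hypotheses \cite{FP20}. For Petrov--Galerkin methods for transport
\cite{DHSW12}, Dahmen and Stevenson \cite{DS19} prove error reduction
in one dimension and obtain partial results in several dimensions.
Optimal rates are known for a ridgelet scheme for advection in a fixed
direction \cite{GO16}. We know of no proof that the loop \eqref{SEMR}
converges for the standard \DGFEM\ for multidimensional hyperbolic
problems, and of no result on its rate.

We address both questions for general Friedrichs systems \cite{Fri58}.
Theorem~\ref{thm:conv} establishes convergence for the class of marking
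strategies considered in \cite{MSV08,KG18}. Theorem~\ref{thm:rate}, our
main result, gives optimal rates for a strategy in which each element
adds up its relative indicators over the iterations and is refined
when the sum reaches one. Theorem~\ref{thm:max} shows that some
departure from the elliptic recipe is needed: the maximum strategy is
not rate optimal, whatever its parameter.

The proofs start from the inequality
\begin{equation}\label{eq:idea}
 \text{error}^2\lesssim\sum_{E}\eta(E)\,a_E(u),
\end{equation}
where $\eta(E)$ is the indicator of the element $E$ and $a_E(u)$ is the
local best approximation error of the exact solution. This is the
energy argument of the a priori theory \cite{JNP84,JP86,EG06}, arranged
as a dual-weighted residual estimate \cite{BR01} with $u$ as its own
weight. It does not say that large indicators sit where $u$ is poorly
approximated. It does say that the indicators are correlated with the
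unknown numbers $a_E(u)$, and these do not change from one iteration to
the next. Adding up normalised vectors that are correlated with a fixed
unknown vector is the idea of the perceptron algorithm \cite{Nov62}.
Our final estimate has the $\ell^1$--$\ell^2$ form familiar from greedy
approximation \cite{BCDD08}, and the averaging of iterates is borrowed
from optimisation \cite{SZ13}.

Optimality is understood with respect to the number of elements, and
the benchmark is the classical a priori bound on the best partition.
Rates above $1/2$ are obtained under Sobolev regularity only, and we
do not prove optimal computational cost. Remark~\ref{rem:limits}
states these limitations precisely.

Section~\ref{sec:main} describes the method and states the results.
Inequality \eqref{eq:idea} is proved in Section~\ref{sec:key}, and the
new marking strategy is analysed in Section~\ref{sec:memory}.
Section~\ref{sec:proof} contains the proofs of convergence and of the
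rates, and Section~\ref{sec:sharp} the lower bounds.

\section{The \ADGM\ and the main results}\label{sec:main}

We write $\scp{\cdot}{\cdot}_\omega$ and $\|\cdot\|_\omega$ for the
inner product and the norm of $L^2(\omega)$, and omit the index if
$\omega=\Omega$. Unless stated otherwise, functions take values in
$\R^\nu$.

Let $\Omega\subset\R^d$, $d\ge2$, be a bounded Lipschitz polytope. For
$f\in L^2(\Omega)$ and $g\in L^2(\partial\Omega)$ we consider the system
\begin{equation}\label{eq:pde}
 Lu:=\sum_{i=1}^dA_i\partial_iu+A_0u=f\quad\text{in }\Omega,
 \qquad Qu=g\quad\text{on }\partial\Omega .
\end{equation}
The matrix fields $A_1,\dots,A_d$ are symmetric and Lipschitz
continuous, and $A_0$ and $Q$ are bounded. For a unit vector $\nn$ let
$D(\nn):=\sum_in_iA_i$; on $\partial\Omega$ we write $D$ for its value
at the outer normal. We assume that, for some $\mu>0$,
\begin{equation}\label{eq:pos}
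 A_0+A_0^T-\sum_{i=1}^d\partial_iA_i\ge2\mu I,\qquad
 (Q+\tfrac12D)\xi\cdot\xi\ge\mu|Q\xi|^2\quad\text{for all }\xi\in\R^\nu,
\end{equation}
almost everywhere in $\Omega$ and on $\partial\Omega$, respectively.

Set $|z|_Q^2:=\scp{(Q+\frac12D)z}{z}_{\partial\Omega}$. The defect of a
function $w\in H^1(\Omega)$ is
\[
 \delta(w):=\|f-Lw\|+
 \sup\big\{\scp{g-Qw}{z}_{\partial\Omega}:
 z\in L^2(\partial\Omega),\ |z|_Q\le1\big\}\in[0,\infty].
\]
Integration by parts gives
$\mu\|z\|^2+|z|_Q^2\le\scp{Lz}{z}+\scp{Qz}{z}_{\partial\Omega}$ for
$z\in H^1(\Omega)$, and hence $\|w-w'\|\lesssim\delta(w)+\delta(w')$.
We assume throughout that $\inf_w\delta(w)=0$. Then all minimising
sequences have the same limit $u\in L^2(\Omega)$, which is the
\emph{strong solution} in the sense of Friedrichs, and
\begin{equation}\label{eq:strong}
 \|u-w\|\lesssim\delta(w)\qquad\text{for all }w\in H^1(\Omega).
\end{equation}
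If \eqref{eq:pde} has a solution $u\in H^1(\Omega)$, then
$\delta(u)=0$. In general, strong solutions may be discontinuous; for
their existence see \cite{Fri58,LP60,Jen04}.

\begin{rem}
The transport problem $Lu=b\cdot\nabla u+cu$ with inflow values
$u_{\rm in}$ corresponds to $Q=\max\{-b\cdot\nn,0\}$ and
$g=Qu_{\rm in}$. In this case
$\delta(w)=\|f-Lw\|+\sqrt2\,\|Q^{1/2}(u_{\rm in}-w)\|_{\partial\Omega}$.
Symmetric hyperbolic systems, such as the acoustic, elastic and Maxwell
equations, are included with time as one of the $d$ variables. The
first condition in \eqref{eq:pos} is then achieved by passing to the
unknown $e^{-\kappa t}u$. Friedrichs' boundary conditions $(M-D)u=0$
with $M+M^T\ge0$ are obtained with $Q=(I+\epsilon Q_0^T)Q_0$, where
$Q_0=\frac12(M-D)$ and $\epsilon>0$ is small.
\end{rem}

\subsection{Discontinuous Galerkin method}

Let $\G_1$ be a partition of $\Omega$ into finitely many simplices or
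parallelepipeds. We fix a rule that splits an element into a bounded
number of children of the same type, each having at most half of its
volume. The set $\F$ of all elements of $\G_1$ and their descendants is
assumed to be uniformly shape regular. Newest vertex bisection and
dyadic subdivision of cubes are examples. A \emph{partition} $\G$ is
any set obtained from $\G_1$ by finitely many splittings; there is no
restriction on hanging nodes. We set $h_E:=|E|^{1/d}$.

For $r\ge0$ let $\Pol_r(E)$ denote the polynomials of degree at most
$r$, and let
\[
 \V(\G):=\prod_{E\in\G}\Pol_r(E)\subset\prod_{E\in\G}H^1(E)=:H^1(\G).
\]
On $\partial E\cap\Omega$ we write $\nn_E$ for the outer normal and
$\jump{v}_E$ for the interior minus the exterior trace of $v$. Let
$S(\nn)=S(-\nn)$ be a bounded symmetric matrix field with
$S(\nn)\xi\cdot\xi\ge\mu|D(\nn)\xi|^2$. Decreasing $\mu$ if necessary,
this covers the upwind flux $S=|D|$ and the Lax--Friedrichs flux, for
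which $S$ is a positive multiple of $I$. With $S_E:=S(\nn_E)$ and
$D_E:=D(\nn_E)$ we define
\[
 \B_\G(v,\phi):=\sum_{E\in\G}\Big(\scp{Lv}{\phi}_E
 +\tfrac12\scp{(S_E-D_E)\jump{v}_E}{\phi|_E}_{\partial E\cap\Omega}\Big)
 +\scp{Qv}{\phi}_{\partial\Omega}.
\]
The \DGFEM\ approximation is the function $u_\G\in\V(\G)$ with
\begin{equation}\label{eq:dg}
 \B_\G(u_\G,\phi)=l(\phi):=\scp{f}{\phi}+\scp{g}{\phi}_{\partial\Omega}
 \qquad\text{for all }\phi\in\V(\G).
\end{equation}
When $\B_\G(v,v)$ is integrated by parts, the terms containing $D_E$
from the two sides of an interface cancel. Therefore
\begin{equation}\label{eq:coercive}
 \enorm{v}^2:=\|v\|^2+\sum_{E\in\G}
 \scp{S_E\jump{v}_E}{\jump{v}_E}_{\partial E\cap\Omega}+|v|_Q^2
 \lesssim\B_\G(v,v)
\end{equation}
for all $v\in H^1(\G)$, and \eqref{eq:dg} has a unique solution.

Constants hidden in $\lesssim$ and $\eqsim$ may depend on $\Omega$,
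$\F$, $\nu$, $r$, $\mu$, the bounds for the coefficients and for $S$,
the constant in \eqref{eq:closure} below, and the exponents in the
statement at hand. They do not depend on the data or on the partition.

\subsection{Error indicators and best approximation}

For $v\in\V(\G)$ and $E\in\G$ we use the indicators
\begin{align*}
 j_\G(v,E)^2&:=\scp{S_E\jump{v}_E}{\jump{v}_E}_{\partial E\cap\Omega}
 +\|g-Qv\|_{\partial E\cap\partial\Omega}^2,\\
 \eta_\G(v,E)^2&:=h_E\|f-Lv\|_E^2+j_\G(v,E)^2,
\end{align*}
and we set $\eta_\G(v)^2:=\sum_{E\in\G}\eta_\G(v,E)^2$. The error is
measured by
\[
 \err_\G(v):=\big(\|u-v\|^2+\eta_\G(v)^2\big)^{1/2}.
\]
For $u\in H^1(\Omega)$ this is a norm of $u-v$ of the usual kind. It
contains the $L^2$-error, the jumps and the weighted error in $Lu$.

\begin{rem}\label{rem:unreliable}
Our model problem is upwind transport in the unit cube:
\begin{equation}\label{eq:model}
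 \begin{gathered}
 \Omega=(0,1)^d,\qquad \nu=1,\qquad L=\partial_1+1,\qquad S(\nn)=|n_1|,\\
 Q=1\ \text{ on }\{x_1=0\},\qquad Q=0\ \text{ elsewhere}.
 \end{gathered}
\end{equation}
Take $d=2$, $r=0$, squares of side $h$, $g=0$, and let $f=\pm1$
alternate on horizontal strips of width $h/2$. Then $u_\G=0$ and
$\eta_\G(u_\G)=h^{1/2}$, whereas $u=(1-e^{-x_1})f$ has a norm
independent of $h$. Thus $\eta_\G$ is not an upper bound for the error.
\end{rem}

For $w\in H^1(\Omega)$ and $E\in\F$ we define
\[
 a_E(w):=h_E^{1/2}\min_{q\in\Pol_r(E)}\|\nabla(w-q)\|_E,\qquad
 a_\G(w)^2:=\sum_{E\in\G}a_E(w)^2 .
\]
The classical a priori estimate \cite{JNP84,JP86,EG06}, which we recover
in \eqref{eq:apriori}, reads $\err_\G(u_\G)\lesssim a_\G(u)$. For smooth
$u$ it gives the order $h^{r+1/2}$. The rates that it admits on optimal
partitions are described by
\[
 |w|_{\A^s}:=\sup_{N\ge0}\ (N+1)^s\min_{\#\G\le\#\G_1+N}a_\G(w),
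 \qquad s>0.
\]

\subsection{Adaptive discontinuous Galerkin method (\ADGM)}

\begin{algo}[\ADGM]
Starting from $\G_1$, repeat for $k=1,2,\dots$
\begin{enumerate}
\item $u_k=\textsf{SOLVE}(\V(\G_k))$;
\item $\{\eta_k(E)\}_{E\in\G_k}=\textsf{ESTIMATE}(u_k,\G_k)$;
\item $\M_k=\textsf{MARK}(\{\eta_j(E)\}_{j\le k,\,E\in\G_j})$;
\item $\G_{k+1}=\textsf{REFINE}(\G_k,\M_k)$.
\end{enumerate}
\end{algo}

We abbreviate $N_k:=\#\G_k$ and $\err_k:=\err_{\G_k}$.

\smallskip\noindent\textbf{\textsf{SOLVE}.} The output is the solution
$u_k=u_{\G_k}$ of \eqref{eq:dg}.

\smallskip\noindent\textbf{\textsf{ESTIMATE}.} We compute
$\eta_k(E):=\eta_{\G_k}(u_k,E)$ and $\eta_k:=\eta_{\G_k}(u_k)$.

\smallskip\noindent\textbf{\textsf{MARK}.} We consider two variants.

\emph{Standard marking.} Fix $\gamma>0$ and let
$\epsilon_k(E):=h_E^\gamma\eta_k(E)$. The choice $\gamma=1/2$ gives the
weights of the negative norm estimates in \cite{HMSW99}. As in
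\cite{MSV08,KG18}, we require that $\M_k\subset\G_k$ satisfies
\begin{equation}\label{eq:standard}
 \epsilon_k(E)\le\Phi\Big(\Big(\sum_{E'\in\M_k}\epsilon_k(E')^2\Big)^{1/2}\Big)
 \qquad\text{for all }E\in\G_k\setminus\M_k,
\end{equation}
where $\Phi$ is a fixed function with $\lim_{t\to0}\Phi(t)=\Phi(0)=0$.
This includes D\"orfler marking, the equidistribution strategy and the
maximum strategy.

\emph{Marking with memory.} Let $\rho_k(E):=\eta_k(E)/\eta_k$, with
$\rho_k(E):=0$ if $\eta_k=0$. Each element carries a counter, which is
zero when the element is created:
\begin{equation}\label{eq:memory}
 \begin{gathered}
 c_k(E):=\sum_{j\le k:\,E\in\G_j}
 \Big(\rho_j(E)+\big(|E|/|\Omega|\big)^{1/2}\Big),\\
 \M_k:=\{E\in\G_k:c_k(E)\ge1\}.
 \end{gathered}
\end{equation}
There are no parameters. The set $\M_k$ may be empty. The volume term
alone would produce uniform refinement, and it is needed only for the
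rates above $1/2$ and in Corollary~\ref{cor:jump}.

\smallskip\noindent\textbf{\textsf{REFINE}.} The partition $\G_{k+1}$ is
a refinement of $\G_k$ in which all marked elements have been split.
For marking with memory we also assume that
\begin{equation}\label{eq:closure}
 N_k-N_1\le C_{\rm cl}\sum_{j<k}\#\M_j\qquad\text{for all }k.
\end{equation}
This is obvious if only the marked elements are split, once each. It
also holds for newest vertex bisection with conforming closure and a
suitable initial labelling \cite{BDD04,Ste08}.

\smallskip
The errors of the $u_k$ need not decrease monotonically. We therefore
also form the averages $U_k\in\V(\G_k)$ given by $U_0:=0$ and
\begin{equation}\label{eq:average}
 U_k:=(1-\tfrac1k)^\lambda\,U_{k-1}
 +\big(1-(1-\tfrac1k)^\lambda\big)u_k,\qquad\lambda:=2r+2.
\end{equation}
They have no influence on the partitions.

\subsection{The main results}

\begin{thm}[Convergence]\label{thm:conv}
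For standard marking \eqref{eq:standard} we have
\[
 \|u-u_k\|\to0\qquad\text{and}\qquad\eta_k\to0\qquad\text{as }k\to\infty.
\]
\end{thm}

\begin{thm}[Optimal rates]\label{thm:rate}
For marking with memory \eqref{eq:memory} we have $N_k\eqsim k^2$, and
the following bounds hold for all $k\ge1$ and all $w\in H^1(\Omega)$.
\begin{enumerate}
\item[(i)] If $0<s<1/2$, then
\[
 \err_k(U_k)\lesssim\delta(w)+|w|_{\A^s}\,N_k^{-s}.
\]
For $s=1/2$ the last term acquires the factor $\log(1+N_k)$.
\item[(ii)] If $\ell\in\{1,\dots,r+1\}$, $1\le\tau\le2$ and
$\ell-d/\tau\ge1-d/2$, then
\[
 \err_k(U_k)\lesssim\delta(w)
 +|w|_{W^{\ell,\tau}(\Omega)}\,N_k^{-(\ell-1/2)/d}.
\]
\end{enumerate}
The same bounds hold for the mean error
$\frac1k\sum_{j=k}^{2k-1}\err_j(u_j)$ of the \DGFEM\ solutions. If
$u\in H^1(\Omega)$ solves \eqref{eq:pde}, one may take $w=u$ and
$\delta(w)=0$.
\end{thm}

Part (i) is rate optimality with respect to $\A^s$. If $2r+1\le d$, for
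instance for affine elements in three or four variables, it covers all
rates up to the order $(r+1/2)/d$ of the method. The condition in (ii)
is the embedding $W^{\ell,\tau}\subset H^1$. On quasi-uniform partitions
the a priori bound gives the rate in (ii) only for $\tau=2$, and it
loses $1/\tau-1/2$ otherwise. For example, for $d=2$, $r=1$ and
$u\in W^{2,1}(\Omega)$ it gives $N^{-1/4}$, while \ADGM\ achieves
$N^{-3/4}$. Thus \ADGM\ realises, for the unknown solution, the gain of
adaptive approximation found by Birman and Solomyak \cite{BS67}. The
rates in (ii) are sharp by Proposition~\ref{prop:lower}. Discontinuous
solutions are treated in Corollary~\ref{cor:jump}.

\begin{thm}[Failure of the maximum strategy]\label{thm:max}
Consider \eqref{eq:model} with $d=2$, $r=1$, $\G_1=\{\Omega\}$ and dyadic
squares. Let $\gamma\ge0$ and $0<\vartheta\le1$, and let \ADGM\ split
exactly the squares in
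\[
 \M_k=\{E\in\G_k:\epsilon_k(E)\ge\vartheta\max_{E'\in\G_k}\epsilon_k(E')\}.
\]
There are $c,C>0$ such that for every sufficiently small power of two
$\varrho$ there exist a smooth solution $u$ and an index $k$ with
\[
 |u|_{\A^{1/2}}\le C\varrho^{-1/2},\quad
 |u|_{W^{2,1}(\Omega)}\le C\varrho^{-1},\quad
 N_k\ge c\varrho^{-2},\quad
 \min_{v\in\V(\G_k)}\err_k(v)\ge c.
\]
\end{thm}

Hence, for the maximum strategy, the bound (i) fails for every
$s\in(1/4,1/2]$, and (ii) fails for $\ell=2$, $\tau=1$. Averaging does
not help. Note that $1/4$ is the rate which uniform refinement achieves
for every $u\in H^1(\Omega)$.

\begin{rem}\label{rem:limits}
We do not know whether (i) holds for $s>1/2$. The quantity $a_\G$ is
isotropic, so on partitions aligned with the flow the true error can be
smaller than our benchmark. Reaching $N$ elements takes $O(N^{1/2})$
steps, so the discrete problems have $O(N^{3/2})$ unknowns in total. We
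also leave open whether Theorem~\ref{thm:conv} holds for $\gamma=0$ and
which rates D\"orfler marking attains.
\end{rem}

\section{A weighted residual bound}\label{sec:key}

We begin with two properties of the local errors $a_E$.

\begin{lem}\label{lem:a}
Let $w\in H^1(\Omega)$ and $E\in\F$. There is $q_E\in\Pol_r(E)$ with
\begin{equation}\label{eq:local}
 h_E^{-1/2}\|w-q_E\|_E+\|w-q_E\|_{\partial E}+h_E^{1/2}\|L(w-q_E)\|_E
 \lesssim a_E(w).
\end{equation}
Moreover,
\begin{equation}\label{eq:tree}
 \sum_{E'\in\F,\ E'\subset E}a_{E'}(w)^2\lesssim a_E(w)^2 .
\end{equation}
\end{lem}

\begin{proof}
Let $q_E$ be the minimiser in the definition of $a_E(w)$ for which
$w-q_E$ has mean value zero. The Poincar\'e and trace inequalities
give \eqref{eq:local}. The descendants of $E$ in generation $i$ are
disjoint and satisfy $h_{E'}\le2^{-i/d}h_E$. Using $q_E$ on each of
them, we see that they contribute at most $2^{-i/d}a_E(w)^2$ to the sum
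in \eqref{eq:tree}.
\end{proof}

In the next estimate it is essential that no term $a_E(w)^2$ appears
on the right-hand side.

\begin{prop}\label{prop:key}
For every partition $\G$ and every $w\in H^1(\Omega)$,
\begin{equation}\label{eq:key}
 \err_\G(u_\G)^2\lesssim\delta(w)^2+\sum_{E\in\G}\eta_\G(u_\G,E)\,a_E(w).
\end{equation}
In particular,
\begin{equation}\label{eq:apriori}
 \err_\G(u_\G)\lesssim\delta(w)+a_\G(w).
\end{equation}
\end{prop}

\begin{proof}
We may assume that $\delta:=\delta(w)$ is finite. We drop $\G$ and
$u_\G$ from the notation for the indicators, denote the sum in
\eqref{eq:key} by $X$, and set $z:=w-u_\G$. Let $q\in\V(\G)$ be given by
the polynomials $q_E$ of Lemma~\ref{lem:a}.

\textbf{Step 1: the energy norm.} The residual
$R:=l-\B_\G(u_\G,\cdot)$ vanishes on $\V(\G)$. For $\phi\in H^1(\G)$ we
have
\begin{multline}\label{eq:res}
 R(\phi)=\sum_{E\in\G}\Big(\scp{f-Lu_\G}{\phi}_E
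 -\tfrac12\scp{(S_E-D_E)\jump{u_\G}_E}{\phi|_E}_{\partial E\cap\Omega}\\
 +\scp{g-Qu_\G}{\phi}_{\partial E\cap\partial\Omega}\Big).
\end{multline}
Since $|(S_E-D_E)\xi|^2\lesssim S_E\xi\cdot\xi$, the last two terms are
bounded by a multiple of $j(E)\|\phi|_E\|_{\partial E}$. Hence
\eqref{eq:local} yields $R(z)=R(w-q)\lesssim X$. As $w$ has no jumps,
\[
 \B_\G(w,z)-l(z)=\scp{Lw-f}{z}+\scp{Qw-g}{z}_{\partial\Omega}
 \le\delta\,\enorm{z}.
\]
Adding the two bounds and using \eqref{eq:coercive}, we obtain
$\enorm{z}^2\lesssim\B_\G(z,z)\lesssim X+\delta\enorm{z}$. Thus
\begin{equation}\label{eq:z}
 \enorm{z}^2\lesssim X+\delta^2 .
\end{equation}

\textbf{Step 2: the face terms.} We have
$\jump{u_\G}_E=-\jump{z}_E$ and $g-Qu_\G=(g-Qw)+Qz$. From
\eqref{eq:pos} we get $\|Qz\|_{\partial\Omega}\lesssim|z|_Q$. Since
$|\cdot|_Q\lesssim\|\cdot\|_{\partial\Omega}$, we also have
$\|g-Qw\|_{\partial\Omega}\lesssim\delta$. Therefore
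\begin{equation}\label{eq:faces}
 \sum_{E\in\G}j(E)^2\lesssim\enorm{z}^2+\delta^2.
\end{equation}

\textbf{Step 3: the element residuals.} Let $\Pi_E$ be the
$L^2(E)$-projection onto $\Pol_r(E)$. In \eqref{eq:res} take
$\phi=\Pi_E(f-Lu_\G)$ on $E$ and $\phi=0$ elsewhere. Then $R(\phi)=0$,
and the inverse trace inequality gives
\begin{equation}\label{eq:proj}
 h_E^{1/2}\|\Pi_E(f-Lu_\G)\|_E\lesssim j(E).
\end{equation}
For $y\in\Pol_r(E)$ we have $\|(I-\Pi_E)Ly\|_E\lesssim\|y\|_E$. To see
this, freeze the $A_i$ at a point of $E$. The frozen principal part
maps $y$ into $\Pol_r(E)$, and the remainder is bounded by a multiple
of $h_E\|\nabla y\|_E+\|y\|_E\lesssim\|y\|_E$. We apply this to
$y=q_E-u_\G=z-(w-q_E)$ in the splitting
\[
 f-Lu_\G=(f-Lw)+L(w-q_E)+Ly .
\]
With \eqref{eq:local}, \eqref{eq:proj} and $h_E\lesssim1$ we find
\[
 \eta(E)\lesssim a_E(w)+x_E,\qquad x_E:=j(E)+\|z\|_E+\|f-Lw\|_E .
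\]
Multiply by $\eta(E)$, sum over $E$, and use Young's inequality. This
gives $\eta^2\lesssim X+\sum_Ex_E^2$, and so $\eta^2\lesssim X+\delta^2$
by \eqref{eq:faces} and \eqref{eq:z}.

Finally, $\|u-u_\G\|\le\|u-w\|+\|z\|$, so \eqref{eq:strong} and
\eqref{eq:z} complete the proof of \eqref{eq:key}. The bound
\eqref{eq:apriori} follows from $X\le\err_\G(u_\G)\,a_\G(w)$.
\end{proof}

\section{Marking with memory}\label{sec:memory}

Throughout this section we assume \eqref{eq:memory} and
\eqref{eq:closure}. By definition,
\begin{equation}\label{eq:unit}
 \sum_{E\in\G_k}\rho_k(E)^2\le1\qquad\text{and}\qquad
 \sum_{E\in\G_k}|E|/|\Omega|=1 .
\end{equation}

\subsection{Sequence of partitions}

\begin{lem}\label{lem:counter}
\begin{enumerate}
\item[(a)] For every $E\in\F$ we have $\sum_{k:\,E\in\G_k}\rho_k(E)\le2$.
\item[(b)] For every $E\in\G_k$ we have $|E|\lesssim k^{-2}$.
\item[(c)] We have $N_k\eqsim k^2$.
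\end{enumerate}
\end{lem}

\begin{proof}
The indices $k$ with $E\in\G_k$ are consecutive. If $E$ belongs to both
$\G_k$ and $\G_{k+1}$, then it was not marked, and $c_k(E)<1$. It
follows that $E$ belongs to at most $2(|\Omega|/|E|)^{1/2}$ of the
partitions, and that its counter is below one before the last of them.
Since $\rho_k(E)\le1$, this proves (a).

Let $E\in\G_k$. Each of $\G_1,\dots,\G_k$ contains $E$ or one of its
ancestors, and the $i$-th ancestor has volume at least $2^i|E|$. Hence
\[
 k\le\sum_{i\ge0}2\big(2^{-i}|\Omega|/|E|\big)^{1/2}\lesssim|E|^{-1/2}.
\]
This proves (b), and with it the lower bound in (c).

An element is marked at most once, and its counter is then at least
one. By \eqref{eq:unit} and the Cauchy--Schwarz inequality,
\[
 \sum_{j<k}\#\M_j\le\sum_{j<k}\sum_{E\in\G_j}
 \Big(\rho_j(E)+\big(|E|/|\Omega|\big)^{1/2}\Big)
 \le2\sum_{j<k}N_j^{1/2}\le2kN_k^{1/2}.
\]
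Now \eqref{eq:closure} gives $N_k^{1/2}\le N_1^{1/2}+2C_{\rm cl}k$.
\end{proof}

\subsection{An oracle inequality}

For $m\ge1$ we set
\[
 \F_m:=\bigcup_{k\ge m}\G_k\qquad\text{and}\qquad
 e_m:=\frac1m\sum_{k=m}^{2m-1}\err_k(u_k).
\]

\begin{prop}\label{prop:oracle}
For all $m\ge1$, $w\in H^1(\Omega)$ and $\HH\subset\F_m$,
\begin{equation}\label{eq:oracle}
 e_m\lesssim\delta(w)+\frac1m\sum_{E\in\HH}a_E(w)
 +\Big(\sum_{E\in\F_m\setminus\HH}a_E(w)^2\Big)^{1/2}.
\end{equation}
\end{prop}

\begin{proof}
We insert $\eta_k(E)=\eta_k\rho_k(E)\le\err_k(u_k)\rho_k(E)$ into
\eqref{eq:key} and solve the resulting quadratic inequality. This gives
\[
 \err_k(u_k)\lesssim\delta(w)+\sum_{E\in\G_k}\rho_k(E)\,a_E(w).
\]
Let $k\ge m$. By \eqref{eq:unit}, the elements outside $\HH$ contribute
at most the last term of \eqref{eq:oracle}. For the others we sum over
$k$ first and use Lemma~\ref{lem:counter}(a):
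\[
 \sum_{k=m}^{2m-1}\ \sum_{E\in\G_k\cap\HH}\rho_k(E)\,a_E(w)
 \le2\sum_{E\in\HH}a_E(w).\qedhere
\]
\end{proof}

Thus an element with large $a_E(w)$ may stay unrefined for many steps,
but its total contribution to the errors of all those steps is bounded
by a multiple of $a_E(w)$. The averaging \eqref{eq:average} turns
bounds for $e_m$ into bounds for every $U_k$.

\begin{lem}\label{lem:average}
For all $k\ge1$,
\[
 \err_k(U_k)\lesssim\sum_{i\ge0:\,2^i\le k}(2^i/k)^\lambda\,e_{2^i}.
\]
In particular, if $0<2s<\lambda$ and $e_m\le\alpha+\beta m^{-2s}$ for all
$m$, then $\err_k(U_k)\lesssim\alpha+\beta N_k^{-s}$. If the hypothesis
holds with $\beta\log(1+m)$ in place of $\beta$, then the conclusion
holds with $\beta\log(1+N_k)$.
\end{lem}

\begin{proof}
By induction, $U_k=k^{-\lambda}\sum_{j\le k}(j^\lambda-(j-1)^\lambda)u_j$,
which is a convex combination. The functional $\err_k$ is convex.
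Moreover, $\err_k(u_j)\le\err_j(u_j)$ for $j\le k$, because refinement
decreases the weights $h_E$ and $u_j$ does not jump across new
interfaces. Therefore
\[
 \err_k(U_k)\le\lambda k^{-\lambda}\sum_{j\le k}j^{\lambda-1}\err_j(u_j).
\]
Grouping the indices $2^i\le j<2^{i+1}$ gives the first claim. The
others follow by summing a geometric series and using $N_k\eqsim k^2$.
\end{proof}

\section{Proof of the main results}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:conv}]
Applying \eqref{eq:apriori} with one fixed function of finite defect,
we see that $\bar\eta:=\sup_k\eta_k$ is finite. For $H>0$ the set
$\F^H:=\{E\in\F:h_E\ge H\}$ is finite, and no element is marked twice.
Hence $\M_k\cap\F^H=\emptyset$ for all large $k$, and for these $k$
\[
 \sum_{E\in\M_k}\epsilon_k(E)^2\le H^{2\gamma}\bar\eta^2 .
\]
Since $H$ is arbitrary, the left-hand side tends to zero. By
\eqref{eq:standard}, so does $\max_{E\in\G_k}\epsilon_k(E)$.

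Now fix $w\in H^1(\Omega)$ and $H>0$. We split the sum in
\eqref{eq:key} according to whether $E\in\F^H$, and obtain
\[
 \err_k(u_k)^2\lesssim\delta(w)^2
 +H^{-\gamma}\max_{E\in\G_k}\epsilon_k(E)\sum_{E\in\F^H}a_E(w)
 +\bar\eta H^{1/2}\|\nabla w\| .
\]
Letting first $k\to\infty$ and then $H\to0$ yields
$\limsup_k\err_k(u_k)\lesssim\delta(w)$. The assertion follows because
$\inf_w\delta(w)=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rate}]
The size of $N_k$ was determined in Lemma~\ref{lem:counter}. All rates
$s$ in the theorem satisfy $2s<\lambda$, so by Lemma~\ref{lem:average}
it suffices to bound $e_m$. We write $a_E=a_E(w)$ and choose $\HH$ in
Proposition~\ref{prop:oracle}.

(i) For $i\ge0$ let $\mathcal P_i$ minimise $a_\G(w)$ among the
partitions with $\#\G\le\#\G_1+2^i-1$. Let $\II_i$ be the set of
elements that were split in forming $\mathcal P_i$. Then
$\#\II_i\le2^i-1$, and in particular $\II_0=\emptyset$. Every
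$E\in\F\setminus\II_i$ is contained in an element of $\mathcal P_i$.
Hence \eqref{eq:tree} gives
\begin{equation}\label{eq:tail}
 \Big(\sum_{E\in\F\setminus\II_i}a_E^2\Big)^{1/2}
 \lesssim a_{\mathcal P_i}(w)\le2^{-is}|w|_{\A^s}.
\end{equation}
Let $I$ be the least integer with $2^I\ge m^2$, and take
$\HH=\F_m\cap\bigcup_{i\le I}\II_i$. By \eqref{eq:tail}, the last term
of \eqref{eq:oracle} is $\lesssim m^{-2s}|w|_{\A^s}$. Every element of
$\HH$ lies in some $\II_i\setminus\II_{i-1}$ with $1\le i\le I$. Thus,
by the Cauchy--Schwarz inequality and \eqref{eq:tail},
\[
 \sum_{E\in\HH}a_E\le\sum_{i=1}^I(\#\II_i)^{1/2}
 \Big(\sum_{E\in\F\setminus\II_{i-1}}a_E^2\Big)^{1/2}
 \lesssim|w|_{\A^s}\sum_{i=1}^I2^{i(1/2-s)} .
\]
The last sum is $\lesssim m^{1-2s}$ for $s<1/2$ and
$\lesssim\log(1+m)$ for $s=1/2$. This proves (i).

(ii) Let $\beta:=\ell-\frac12+\frac d2-\frac d\tau\ge\frac12$. The
embedding $W^{\ell,\tau}\subset H^1$ and the Bramble--Hilbert lemma on
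a reference element give, after scaling,
$a_E\lesssim h_E^\beta|w|_{W^{\ell,\tau}(E)}$. For almost every
$x\in\Omega$, the elements of $\F_m$ that contain $x$ form a chain in
which the volume is at least halved at each step. By
Lemma~\ref{lem:counter}(b), the sum of $h_E^{\beta\tau}$ over this
chain is $\lesssim m^{-2\beta\tau/d}$. Consequently,
\begin{equation}\label{eq:Theta}
 \Theta:=\Big(\sum_{E\in\F_m}a_E^\tau\Big)^{1/\tau}
 \lesssim m^{-2\beta/d}\,|w|_{W^{\ell,\tau}(\Omega)} .
\end{equation}
We may assume that $\Theta>0$. Set $t:=m^{-2/\tau}\Theta$ and
$\HH:=\{E\in\F_m:a_E>t\}$. Since $1\le\tau\le2$,
\begin{align*}
 \frac1m\sum_{E\in\HH}a_E&\le\frac1m\,t^{1-\tau}\Theta^\tau
 =m^{1-2/\tau}\Theta,\\
 \Big(\sum_{E\in\F_m\setminus\HH}a_E^2\Big)^{1/2}
 &\le\big(t^{2-\tau}\Theta^\tau\big)^{1/2}=m^{1-2/\tau}\Theta .
\end{align*}
As $1-2/\tau-2\beta/d=-2(\ell-1/2)/d$, the assertion follows from
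\eqref{eq:oracle} and \eqref{eq:Theta}.
\end{proof}

The function $w$ in Proposition~\ref{prop:oracle} may depend on $m$.
This gives rates for solutions with jumps. For a set
$\Sigma\subset\overline\Omega$ let
$\Sigma_\varepsilon:=\{x\in\Omega:\dist(x,\Sigma)\le\varepsilon\}$.

\begin{cor}[Discontinuous solutions]\label{cor:jump}
Suppose that $|\Sigma_\varepsilon|\le K\varepsilon$ for all
$\varepsilon>0$, and that for every $\varepsilon\in(0,1]$ there is
$w_\varepsilon\in W^{r+1,\infty}(\Omega)$ with
\[
 \delta(w_\varepsilon)\le K\varepsilon^{1/2}\qquad\text{and}\qquad
 |\nabla^{r+1}w_\varepsilon|\le
 K\big(1+\varepsilon^{-r-1}\chi_{\Sigma_\varepsilon}\big).
\]
Then, for marking with memory and with a constant depending on $K$,
\[
 \err_k(U_k)\lesssim N_k^{-s},\qquad
 s:=\min\Big\{\frac1{2d},\ \frac{2r+1}{2(2r+2)(d-1)+2}\Big\}.
\]
If $2r+1=d$, there is an additional factor $\log(1+N_k)$.
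\end{cor}

The hypothesis holds, for example, for \eqref{eq:model} with $f=0$ and
piecewise smooth inflow data that jump across Lipschitz hypersurfaces
of the inflow face. One obtains $w_\varepsilon$ by mollifying the data.
On quasi-uniform partitions, \eqref{eq:apriori} with the best
$\varepsilon$ gives the rate $\frac{2r+1}{2d(2r+2)}$, which is always
smaller than $s$. We do not claim that $s$ is optimal.

\begin{proof}
Let $H:=m^{-2/d}$, $\varepsilon\in[H,1]$ and
$h_*:=\varepsilon^{(2r+2)/(2r+1)}$. The elements of $\F_m$ have diameter
$\lesssim H$. Those not meeting $\Sigma_\varepsilon$ satisfy
$\sum_Ea_E(w_\varepsilon)^2\lesssim H^{2r+1}\le\varepsilon$, by the
chain argument used for \eqref{eq:Theta}. The remaining ones lie in
$\Sigma_{C\varepsilon}$. For each $h$, at most $O(\varepsilon h^{-d})$
of them have $h/2<h_E\le h$, and these satisfy
$a_E(w_\varepsilon)\lesssim\varepsilon^{-r-1}h^{r+(d+1)/2}$.

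Let $\HH$ consist of the elements of $\F_m$ that meet
$\Sigma_\varepsilon$ and have $h_E>h_*$. The square of the last term in
\eqref{eq:oracle} is then
$\lesssim\varepsilon+\varepsilon^{-2r-1}h_*^{2r+1}=2\varepsilon$. Hence
\[
 e_m\lesssim\varepsilon^{1/2}
 +m^{-1}\varepsilon^{-r}\sum_hh^{\,r+(1-d)/2},
\]
where $h$ runs through the powers of two with
$h_*\lesssim h\lesssim H$. If $2r+1\ge d$, then $s=1/(2d)$ and we take
$\varepsilon=H$. The right-hand side becomes $O(H^{1/2})=O(m^{-2s})$,
with a factor $\log(1+m)$ if $2r+1=d$. If $2r+1<d$, the second term is
$\lesssim m^{-1}\varepsilon h_*^{-d/2}$. We take
$\varepsilon=m^{-4s}\ge H$, for which $m^2=\varepsilon h_*^{-d}$, and
again obtain $e_m\lesssim\varepsilon^{1/2}=m^{-2s}$.
Lemma~\ref{lem:average} concludes the proof.
\end{proof}

\section{Lower bounds}\label{sec:sharp}

\subsection{Sharpness of the rates}

No choice of partitions improves on Theorem~\ref{thm:rate}(ii).

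\begin{prop}\label{prop:lower}
Consider \eqref{eq:model} with any family $\F$ as in
Section~\ref{sec:main}.
\begin{enumerate}
\item[(a)] For $u=x_1^{r+1}$ and every partition $\G$,
\[
 \|u-u_\G\|^2+\sum_{E\in\G}j_\G(u_\G,E)^2\gtrsim(\#\G)^{-(2r+1)/d}.
\]
\item[(b)] For $1\le\ell\le r+1$ and $N\ge1$ there is a smooth $u$ with
$|u|_{W^{\ell,\infty}(\Omega)}\le1$ such that
$\err_\G(v)\gtrsim N^{-(\ell-1/2)/d}$ whenever $\#\G\le N$ and
$v\in\V(\G)$.
\end{enumerate}
\end{prop}

\begin{proof}
(a) On $E$ we have $f-Lu_\G=(r+1)x_1^r-\partial_1u_\G+(u-u_\G)$ with
$\partial_1u_\G\in\Pol_{r-1}(E)$, where $\Pol_{-1}:=\{0\}$. By shape
regularity, the $L^2(E)$-distance of $x_1^r$ from $\Pol_{r-1}(E)$ is
$\gtrsim h_E^r|E|^{1/2}$. Hence \eqref{eq:proj} gives
\[
 |E|^{1+(2r+1)/d}\lesssim j_\G(u_\G,E)^2+\|u-u_\G\|_E^2 .
\]
Now sum over $E$ and apply Jensen's inequality.

(b) Let $u=\varrho^\ell\sin(x_1/\varrho)$ with $\varrho=cN^{-1/d}$ and
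$0<c\le1$. Then $f=\varrho^{\ell-1}(1+\varrho^2)^{1/2}\psi$, where
$\psi=\cos(x_1/\varrho-\varphi)$ for some phase $\varphi$. The elements
with $|E|\ge1/(2N)$ cover at least half of $\Omega$, and they satisfy
$\varrho/h_E\lesssim c$. On such an element, integration by parts in
$x_1$ shows that
\[
 \big|\|\psi\|_E^2-\tfrac12|E|\big|\lesssim c|E|\qquad\text{and}\qquad
 |\scp{\psi}{q}_E|\lesssim c|E|^{1/2}\|q\|_E\quad\text{for }q\in\Pol_r(E).
\]
Since $Lv\in\Pol_r(E)$, we get
$\|f-Lv\|_E^2\ge\varrho^{2\ell-2}|E|/4$ once $c$ is fixed small enough.
Thus $\eta_\G(v)^2\gtrsim N^{-1/d}\varrho^{2\ell-2}$, which is the
claim.
\end{proof}

\subsection{The maximum strategy}

In the following example the source first builds up an oscillation
slowly and then removes it quickly. The discrete solution notices only
the removal, and so it emits a spurious wave. The maximum strategy
follows this wave downstream before it refines the place where the
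error was made.

\begin{proof}[Proof of Theorem~\ref{thm:max}]
Let $n\ge4$ be a power of two, to be fixed in terms of $\vartheta$, and
let $\varrho$ be small in terms of $n$. Choose smooth functions
$\chi_\pm\ge0$ with integral one, such that $\chi_+\le2/n$ is supported
in $(0,n-1)$ and $\chi_-$ is supported in $(n,n+1)$. With
$\chi:=\chi_+-\chi_-$ we set $g=0$ and
\begin{align*}
 u&:=e^{-x_1}\cos(2\pi x_2/\varrho)\int_0^{x_1/\varrho}\chi(t)\,dt,\\
 f&:=Lu=\varrho^{-1}e^{-x_1}\cos(2\pi x_2/\varrho)\,\chi(x_1/\varrho).
\end{align*}
We call the dyadic squares of side $\varrho$ \emph{cells}. Those in
$\{x_1\le(n-1)\varrho\}$ are \emph{source cells}, and those in
$\{n\varrho\le x_1\le(n+1)\varrho\}$ are \emph{sink cells}. A cell is
\emph{split} in $\G$ if it is not contained in an element of $\G$. The
function $\cos(2\pi y)$ is orthogonal to the affine functions on
$(0,1)$. Therefore
\begin{equation}\label{eq:orth}
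 f\perp\Pol_1(E)\quad\text{on every dyadic square $E$ with }h_E\ge\varrho .
\end{equation}
In this proof $C_n$ denotes constants that depend on $n$, while
$\lesssim$ and $\gtrsim$ are independent of $n$.

\textbf{Step 1: norms of $u$.} The function $u$ is supported in the
strip $\{x_1\le(n+1)\varrho\}$, and $|\nabla^iu|\le C_n\varrho^{-i}$ for
$i\le2$. Hence $|u|_{W^{2,1}(\Omega)}\le C_n\varrho^{-1}$. Let $\G^h$
be obtained by splitting the squares that meet the strip until they
have side $h$. Then
\[
 \#\G^h\le C_n(h^{-1}+\varrho h^{-2}),\qquad
 a_{\G^h}(u)^2\le C_n\min\{h/\varrho,(h/\varrho)^3\},
\]
so that $\#\G^h\,a_{\G^h}(u)^2\le C_n\varrho^{-1}$. Since
$\#\G^{h/2}\le4\#\G^h$, this gives
$|u|_{\A^{1/2}}\le C_n\varrho^{-1/2}$.

\textbf{Step 2: the source cells.} Let $\G$ be a partition in which no
source cell is split. Consider an element whose left edge lies in
$\{x_1<n\varrho\}$. Either it has side at least $\varrho$, or it lies in
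the column between source and sink cells, where $f=0$. In both cases
$f$ is orthogonal to $\Pol_1$ on it. The upwind scheme couples an
element only to its left neighbours. By induction on the position of
the left edge, $u_\G=0$ on all these elements. If a source cell $E$
belongs to $\G$, its face terms therefore vanish, and
\begin{equation}\label{eq:source}
 \eta_\G(u_\G,E)^2=\varrho\|f\|_E^2\le4\varrho/n^2 .
\end{equation}
Moreover, by \eqref{eq:orth}, every $v\in\V(\G)$ satisfies
\begin{equation}\label{eq:big}
 \eta_\G(v)^2\ge\varrho\|f\|^2_{\{x_1\le(n-1)\varrho\}}
 \gtrsim\int\chi_+^2\ge1/n .
\end{equation}

\textbf{Step 3: a larger indicator downstream.} We claim that there are
$c_0>0$, independent of $n$, and $t=t(n)\in(0,1)$ with the following
property. If no source cell is split in $\G$ and $\#\G<t\varrho^{-2}$,
then some $E_*\in\G$ satisfies
\begin{equation}\label{eq:front}
 h_{E_*}\ge\varrho\qquad\text{and}\qquad\eta_\G(u_\G,E_*)^2\ge c_0\varrho .
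\end{equation}

Suppose first that some sink cell is not split, and let $E_*$ be the
element containing it. Then \eqref{eq:orth} gives
$\eta_\G(u_\G,E_*)^2\ge\varrho\|f\|_{E_*}^2\gtrsim\varrho\int\chi_-^2
\ge\varrho$.

Otherwise all sink cells are split, and so all elements meeting the
strip have side at most $n\varrho$. Then
$a_\G(u)^2\le n\varrho\|\nabla u\|^2\le C_n$, and \eqref{eq:apriori}
yields $\|u_\G\|^2\le C_n$. Hence, on at least half of the $1/\varrho$
horizontal rows of cells, the integral of $u_\G^2$ is at most
$2C_n\varrho$. Each of these rows has at least $t/(2\varrho)$ cells in
$\{n\varrho\le x_1\le t\}$. If all of them were split, we would have
$\#\G\ge t\varrho^{-2}$. So one of these rows contains an unsplit cell
in that range. Take the leftmost such cell, and let
$\Gamma\subset\{x_1=x_*\}$ be its left edge. Let $\omega$ be the part of
the row between $x_1=n\varrho$ and $x_1=x_*$. It consists of split cells
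and contains the sink cell of the row.

Let $y\in(0,1)$ be the fractional part of $x_2/\varrho$. Define
$\zeta:=4|y-\frac12|-1$ on $\omega$ and $\zeta:=0$ elsewhere. Then
$\zeta\in\V(\G)$ and $|\zeta|\le1$. As a function of $y$, it is
orthogonal to the affine functions, and its inner product with
$\cos(2\pi y)$ is $4/\pi^2$. We test \eqref{eq:dg} with $\zeta$ and
integrate in $x_1$. Since the inflow into $\omega$ vanishes by Step~2,
\[
 \scp{u_\G^-}{\zeta}_\Gamma+\scp{u_\G}{\zeta}_\omega=\scp{f}{\zeta}_\omega ,
\]
where $u_\G^-$ and $\zeta$ on $\Gamma$ are the traces from the left. We
have
\[
 |\scp{f}{\zeta}_\omega|\ge\frac{4\varrho}{e\pi^2}\qquad\text{and}\qquad
 |\scp{u_\G}{\zeta}_\omega|\le(2C_n\varrho)^{1/2}(t\varrho)^{1/2}.
\]
For $t$ small in terms of $n$, it follows that
$|\scp{u_\G^-}{\zeta}_\Gamma|\gtrsim\varrho$. Let $E_*$ be the element
containing the unsplit cell. The cell to the left of $\Gamma$ is split,
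so $\Gamma\subset\partial E_*$. The trace of $u_\G|_{E_*}$ on $\Gamma$
is affine and hence orthogonal to $\zeta$. Therefore
$\|\jump{u_\G}_{E_*}\|_\Gamma^2\gtrsim\varrho$, which proves
\eqref{eq:front}.

\textbf{Step 4: conclusion.} Fix $n>2/(\vartheta c_0^{1/2})$. Suppose
that no source cell is split in $\G_k$ and that $N_k<t\varrho^{-2}$. By
\eqref{eq:source} and \eqref{eq:front}, every source cell $E\in\G_k$
satisfies $\epsilon_k(E)<\vartheta\,\epsilon_k(E_*)$. It is not marked,
so no source cell is split in $\G_{k+1}$ either. At least one element
is marked in each step. Hence there is a first index $k$ with
$N_k\ge t\varrho^{-2}$, and by induction no source cell is split in
this $\G_k$. Now \eqref{eq:big} and Step~1 complete the proof.
\end{proof}

\end{document}
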